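\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\setlist{topsep=4pt,itemsep=3pt,parsep=0pt}
\title{Dynamic Steiner Forest under Demand and Edge Updates:\\ The Deterministic Price of Low Recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}
\begin{abstract}
The Steiner forest problem asks for a cheapest network connecting given pairs of points. When pairs arrive and depart, one would like to keep a good network while changing few of its edges per update; this number is the \emph{recourse}. For Steiner tree, a constant ratio is possible with constant amortized recourse [Gupta and Kumar, SODA'14]. For Steiner forest, a constant ratio with logarithmic recourse is known when pairs only arrive [Long, Mahabadi, Sarkar, and Tarnawski, ICALP'26].

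We determine the deterministic trade-off in the fully dynamic setting. On $n$-point metrics, the optimal competitive ratio with amortized recourse $r$ is $\Theta((\log\log_r n)^2)$ for all $\log^3 n\le r\le\sqrt n$. In particular, it is $\Theta((\log\log n)^2)$ for recourse $\log^c n$ with $c\ge3$. The algorithm runs in polynomial time, and the lower bound is unconditional and holds on the line. We also treat graphs under edge updates. If routes may share edges, a $(2+\eps)$-approximate forest can be maintained with $O(\eps^{-1}\log n)$ amortized route changes per edge or demand update. If routes are paid for separately, the lower bound holds even with fixed demands.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In the \emph{Steiner forest problem} we are given a weighted graph and a set of vertex pairs, called demands, and we seek a cheapest subgraph connecting the two vertices of every demand. Steiner tree is the case in which all demands have a common endpoint. The primal--dual algorithm of Agrawal, Klein, and Ravi~\cite{AKR95} and Goemans and Williamson~\cite{GW95} gives a $2$-approximation, a factor that was beaten only recently~\cite{AGH25,GT25}. We study the \emph{dynamic} problem, in which demands or edges are inserted and deleted.

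For Steiner tree, a good solution can be kept by small repairs. Imase and Waxman~\cite{IW91} initiated this line of work, and Gupta and Kumar~\cite{GK14} obtained a constant ratio with a constant amortized number of edge changes under terminal insertions and deletions. Small repairs also underlie the fast algorithms of \L\k{a}cki et al.~\cite{LOP15} for terminal updates, and the recent algorithm of Giliberti, Hajiaghayi, Mahdavi, and Yang~\cite{GHMY26} for edge updates. The latter freezes a tree for a phase and reconnects its few surviving pieces, obtaining a constant ratio in $\widetilde O(n^{1/2+\zeta})$ amortized time.

A low-recourse algorithm for Steiner forest was asked for in~\cite{GK14,GGK18}. Long, Mahabadi, Sarkar, and Tarnawski~\cite{LMST26} recently gave one for insertions, with a constant ratio and $O(\log n)$ amortized recourse. With deletions, we know of no published polylogarithmic-recourse algorithm with ratio $o(\log n)$, and of no published bound excluding a constant ratio. This leaves the following question:
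\begin{center}
\emph{How good a Steiner forest can be maintained under insertions and deletions\\ with a given number of changes per update?}
\end{center}

\paragraph{Our Contribution.}
We answer the question for deterministic algorithms, up to a constant factor. Logarithms are binary unless a base is shown.

\begin{theorem}\label{thm:main}
Let $n$ be sufficiently large. Consider Steiner forest on $n$-point metrics under demand insertions and deletions.
\begin{enumerate}[label=(\roman*)]
\item For $\log^3 n\le r\le\sqrt n$, there is a deterministic polynomial-time algorithm with amortized recourse $r$ and competitive ratio $O((\log\log_r n)^2)$.
\item For $2\le r\le\sqrt n$, every deterministic algorithm with amortized recourse $r$ has competitive ratio $\Omega((\log\log_r n)^2)$. This holds on the line and with unlimited computation.
\end{enumerate}
\end{theorem}

Equivalently, for a large constant $\alpha$, the recourse needed for ratio $\alpha$ is $n^{2^{-\Theta(\sqrt\alpha)}}$. Thus the guarantee of~\cite{GK14} does not extend to forests, and that of~\cite{LMST26} does not extend to deletions. Since writing a change takes time, part~(ii) is also an unconditional lower bound on the update time of deterministic algorithms that store their forest explicitly.

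Our second result concerns graphs under edge updates, the model of~\cite{GHMY26}. One update can force a long path into the solution, so here the solution is a list of paths, called \emph{routes}, and recourse counts routes. The \emph{shared cost} of the list is the weight of the union of its routes. Its \emph{unshared cost} is the sum of their weights.

\begin{theorem}\label{thm:graph}
Consider Steiner forest in a connected $n$-vertex graph under insertions and deletions of both edges and demands.
\begin{enumerate}[label=(\roman*)]
\item For $0<\eps\le1$, a deterministic polynomial-time algorithm maintains shared cost at most $(2+\eps)\OPT$ with amortized recourse $O(\eps^{-1}\log n)$.
\item For fixed $0<\zeta\le1$, unshared cost $O(\OPT/\zeta)$ can be maintained deterministically with amortized recourse $O(n^\zeta)$. For $2\le r\le\sqrt n$, every deterministic algorithm with amortized recourse $r$ has ratio $\Omega((\log\log_r n)^2)$ for unshared cost, even if the demands never change.
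\end{enumerate}
\end{theorem}

Our algorithms control recourse, and we do not claim sublinear update time for them. We also do not determine the optimal ratio for $r<\log^3 n$, for unshared cost under edge updates, or for randomized algorithms against an oblivious adversary.

\subsection{Technical Overview}

\subsubsection{Baselines}
Table~\ref{tab} lists the closest results. To see what makes forests difficult, place many short disjoint demands along a line, and then add one long demand that spans them. The optimum reuses the short edges and pays only for the gaps. An algorithm that does the same must insert one edge per gap, and the long demand may leave immediately. A single direct edge avoids these changes but pays again for the whole line. If this happens at each of $L$ scales, the cost can reach $L\cdot\OPT$.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
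Problem & Updates & Ratio & Amortized recourse\\
\midrule
Tree~\cite{GK14} & terminal insertions, deletions & $O(1)$ & $O(1)$\\
Forest~\cite{LMST26} & demand insertions & $O(1)$ & $O(\log n)$\\
\midrule
Forest, Theorem~\ref{thm:main} & demand insertions, deletions & $\Theta((\log\log_r n)^2)$ & $r$\\
Forest, Theorem~\ref{thm:graph}(i) & demand and edge updates & $2+\eps$ & $O(\eps^{-1}\log n)$ routes\\
\bottomrule
\end{tabular}
\caption{Deterministic bounds. The last row uses shared cost.}\label{tab}
\end{table}

\subsubsection{A layered primal--dual framework}
We split one run of the primal--dual algorithm into $L$ levels according to the number of moats still growing. Level $j$ stops when about $N_j$ moats remain, and it is rebuilt every $N_j$ updates, where $N_j$ decreases geometrically. At any moment of the growth, an update spoils at most two moats. Hence almost all of each level's dual survives until its next rebuild. This gives a $(2+\eps)$-approximate forest in which level $j$ contributes $O(N_{j-1}/\eps)$ routes.

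\subsubsection{Fully dynamic framework}
A route may run through many trees of earlier levels, so it must be replaced by a few metric edges. We prepare for this in advance. Given a forest of weight $M$, we buy a \emph{connector} of weight $O(KM)$. Afterwards, any path can be replaced by just two edges and the connector, at cost roughly $1+1/K$ times the part of the path outside the forest.

We build connectors for dyadic intervals of levels. A route passes through $O(\log L)$ of them, so $K=\Theta(\log L)$ keeps the total stretch constant. Each level lies in $O(\log L)$ intervals, so all connectors together cost $O(\log^2L)\cdot\OPT$. Recourse $r$ allows $L=O(\log_r n)$.

\subsubsection{The lower bound}
Both logarithms are necessary. Suppose that some construction forces ratio $A$. We lay copies of it over one interval, at increasing scales. If the algorithm connects the whole interval once demands cover a fraction $p$ of it, its ratio rises by about $1/p$. If it waits, the copies overlap. The optimum pays for the overlap once and the algorithm pays twice, so the ratio rises by about $Ap$. Either way it rises by $\Omega(\sqrt A)$, while the number of scales grows by a constant factor. After $k$ steps the ratio is $\Omega(k^2)$.

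The main difficulty is that the algorithm can steer later copies away from earlier ones. We handle this by proving the inductive claim for an arbitrary weight function on the line, with an error quadratic in that function.

\subsection{Related Work}

\paragraph{Recourse in network design.}
Without recourse, the optimal online ratio is $\Theta(\log n)$ for both trees~\cite{IW91} and forests~\cite{BC97}. For trees under insertions, Megow et al.~\cite{MSVW12} obtained a constant ratio with constant amortized recourse, and Gu, Gupta, and Kumar~\cite{GGK13} with one swap per arrival. Long et al.~\cite{LMST26} identified paths through inactive clusters as the obstacle for forests. They overcome it by keeping certain edges permanently, which relies on the absence of deletions.

\paragraph{Rebuilding and primal--dual methods.}
Our levels follow the logarithmic method~\cite{BS80} and iterate the periodic rebuilding used in~\cite{GHMY26}. The idea of tolerating invalid moats while most moats remain valid is due to Gupta and Kumar~\cite{GK14}. A related idea appears in dynamic set cover~\cite{BHN19}. The connector spends a budget proportional to the weight already bought, as in the prize-collecting clustering of Bateni, Hajiaghayi, and Marx~\cite{BHM11}. The dyadic intervals are those of a Fenwick tree~\cite{Fen94}.

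\paragraph{Lower bounds.}
Bhore, Filtser, and T\'oth~\cite{BFT24} prove a lower bound relating ratio and recourse for perfect matching on the line. The rent-or-buy choices at nested scales in our construction resemble those in Meyerson's parking permit problem~\cite{Mey05}.

\paragraph{Organization.}
Section~\ref{sec:prelim} defines the models. Section~\ref{sec:shared} gives the algorithm for shared routes, and Section~\ref{sec:metric} converts it to the metric model. Section~\ref{sec:lower} proves the lower bounds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Model and Assumptions}
The point set $V$ has size $n\ge2$, and $D$ denotes the current set of demands. A set $P$ of pairs \emph{spans} $D$ if the two endpoints of every demand lie in one component of $(V,P)$. For a length function $d$, we write $d(P)$ for the total length of $P$. Subscripts such as $P_{<j}$ denote unions.

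\paragraph{Metric model.}
We are given a metric $d$ on $V$. The set $D$ starts empty, and each update inserts or deletes a demand. The algorithm holds a set $Y$ of pairs that spans $D$; as in~\cite{LMST26}, it may contain cycles. Let $\OPT$ be the least length of such a set. The algorithm is \emph{$\alpha$-competitive} if $d(Y)\le\alpha\OPT$ after every update. It has \emph{amortized recourse $r$} if, for every $t$, it adds or removes at most $rt$ pairs during the first $t$ updates. Remark~\ref{rem:online} covers metrics that are revealed gradually.

\paragraph{Graph model.}
We are given a graph on $V$ with positive weights $w$, which stays connected at all times. Each update inserts or deletes an edge or a demand. A reinserted edge counts as a new edge. The algorithm holds a list of simple paths of the current graph whose endpoint pairs span $D$. Recourse counts the routes added or removed after initialization, and $\OPT$ is the least weight of a subgraph spanning $D$.

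\subsection{Moats}
Let $\delta(S)$ be the set of edges with exactly one endpoint in $S\subseteq V$. The set $S$ \emph{separates} a demand if it contains exactly one of its endpoints. We use the standard dual bound of~\cite{AKR95,GW95}.

\begin{lemma}\label{lem:dual}
Let $y_S\ge0$ be supported on sets that separate some demand. If $\sum_{S:e\in\delta(S)}y_S\le w(e)$ for every edge $e$, then $\sum_Sy_S\le\OPT$.
\end{lemma}
\begin{proof}
An optimal solution $F^*$ contains an edge of $\delta(S)$ whenever $y_S>0$. Hence $\sum_Sy_S\le\sum_{e\in F^*}\sum_{S:e\in\delta(S)}y_S\le w(F^*)$.
\end{proof}

\section{Algorithm for Shared Routes}\label{sec:shared}

\subsection{Algorithm}
Fix an integer $R\ge2$ and $0<\eps\le1$, and put
\[
L=\lceil\log_Rn\rceil,\qquad N_j=R^{L-j},\qquad\gamma=\lceil12/\eps\rceil.
\]
There are levels $1,\dots,L$. All are built at initialization. After update $t$, we rebuild every level $j$ with $N_j\mid t$, in increasing order. Thus a level is always rebuilt together with all later levels, and fewer than $N_j$ updates have occurred since level $j$ was last built.

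Level $j$ stores dual values $y^j_S$, a forest $T_j$, and a list of routes with endpoint pairs $P_j$. The \emph{load} of an edge $e$ is the sum of $y^j_S$ over all stored levels $j$ built while $e$ was present and all $S$ with $e\in\delta(S)$. The edge is \emph{tight} if its load equals $w(e)$. To rebuild levels, we discard their data and run the following steps for each of them, with $T_0=\emptyset$.

\begin{enumerate}[label=(\arabic*)]
\item \emph{Grow moats.} Let $T$ consist of the edges of $T_{j-1}$ that are still present. A component of $(V,T)$ is \emph{active} if it separates a current demand. While more than $\gamma(N_j-1)$ components are active, raise $y^j_S$ at unit rate for all active $S$ until an edge between two components is tight, and add one such edge to $T$. Let $T_j$ be the final forest.
\item \emph{Select demands.} Let $D_j\subseteq D$ be minimal such that $P_{<j}\cup D_j$ spans $D$. Let $Q_j\subseteq D_j$ be minimal such that $T_j\cup Q_j$ spans $D_j$. Then $T_j\cup Q_j$ is a forest.
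\item \emph{Prune.} For each demand in $D_j$, take the path between its endpoints in $T_j\cup Q_j$. Let $F_j$ be the set of $T_j$-edges on these paths.
\item \emph{Form routes.} Cut $F_j$ at the endpoints of $D_j$ and at its vertices of degree at least three. The resulting edge-disjoint paths are the routes of level $j$.
\end{enumerate}
When an edge is deleted, every route containing it is replaced by its two remaining subpaths, and trivial paths are dropped. This affects at most one route per level. The solution is the list of all routes, and $F$ denotes their union.

\subsection{Feasibility and Recourse Analysis}
\begin{lemma}\label{lem:size}
When level $j$ is built, it has at most $4(\gamma+1)N_{j-1}$ routes. After every update, $P_{\le L}$ spans $D$. The amortized recourse is $O(\gamma RL)$.
\end{lemma}
\begin{proof}
The pairs of $Q_j$ form a forest on the active components of $T_j$, so $|Q_j|\le\gamma(N_j-1)$. By construction, $P_j\cup Q_j$ spans $D_j$. Hence $P_{\le j}\cup Q_j$ spans $D$ when level $j$ is built. Level $L$ is rebuilt after every update and has $Q_L=\emptyset$, which proves feasibility.

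Until level $j$ is next rebuilt, $P_{\le j}\cup Q_j$ continues to span $D$ if we add one pair for each inserted demand and each deleted edge. Since $D_{j+1}$ is a spanning forest of $D$ after contracting $P_{\le j}$, it follows that $|D_{j+1}|\le(\gamma+1)N_j$. Also $|D_1|<n\le N_0$.

Every leaf of $F_j$ is an endpoint of $D_j$. So $F_j$ has at most $2|D_j|$ vertices of degree at least three, and it is cut into at most $4|D_j|$ routes. Rebuilding level $j$ therefore makes $O(\gamma N_{j-1})$ changes once every $N_j$ updates. Splitting routes makes $O(L)$ further changes per update.
\end{proof}

\subsection{Approximation Analysis}
\begin{lemma}\label{lem:cost}
After every update, $w(F)\le(2+\eps)\OPT$.
\end{lemma}
\begin{proof}
Call a set \emph{touched at level $j$} if it contains an endpoint of an edge or demand updated since level $j$ was built. An untouched set with $y^j_S>0$ still separates a demand, and every current edge leaving it counts $y^j_S$ in its load. Loads never exceed weights, so Lemma~\ref{lem:dual} gives
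\begin{equation}\label{eq:low}
\sum_j\ \sum_{S\text{ untouched at level }j}y^j_S\le\OPT.
\end{equation}
We have $F\subseteq T_L$, and all edges of $T_L$ are tight. Thus
\begin{equation}\label{eq:up}
w(F)\le\sum_j\sum_Sy^j_S\,|\delta(S)\cap F|.
\end{equation}

Consider a moment during the growth of level $j$. Let $T$ be the forest at that moment and $a$ its number of active components. Let $q<N_j$ be the number of updates since level $j$ was built, so $a>\gamma q$. At most $2q$ components are touched. Hence the left side of~\eqref{eq:low} grows at rate at least $a-2q$.

Form a multigraph $H$ from $F$ by contracting the components of $T$ and dropping loops and isolated nodes. The edges of $T$ that are still present lie in the forest $T_L$, and they split the components of $T$ into at most $q$ additional parts. Contracting these parts leaves $F$ acyclic. Therefore $|E(H)|\le|V(H)|+q$.

We claim that a node $C$ of $H$ that is neither active nor touched has degree at least two. Take an edge $e\in F$ leaving $C$. It belongs to $F_i$ for some $i\ge j$, because surviving edges of earlier levels lie in $T$. So $e$ lies on a cycle made of edges of $F_i$ and pairs of $D_i$. No demand present at the building of level $i$ is separated by $C$. The cycle leaves $C$ an even number of times, so another edge of $F_i$ leaves $C$. That edge is still present because $C$ is untouched. This proves the claim.

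The total degree of $H$ is at most $2|V(H)|+2q$. Subtracting two for each node covered by the claim, the active nodes have total degree at most $2(a+2q)+2q$. So the right side of~\eqref{eq:up} grows at rate at most $2a+6q$. Finally,
\[
\frac{2a+6q}{a-2q}\le2+\frac{10}{\gamma-2}\le2+\eps.\qedhere
\]
\end{proof}

Taking $R=2$ proves Theorem~\ref{thm:graph}(i). The routes within a level are edge-disjoint, so the unshared cost is at most $L\,w(F)$. Taking $R=\lceil n^\zeta\rceil$ and $\eps=1$ proves the upper bound in Theorem~\ref{thm:graph}(ii).

\section{Fully Dynamic Algorithm}\label{sec:metric}
We now prove Theorem~\ref{thm:main}(i). For a pseudometric $\varrho$ and a set $F$ of pairs, let $\varrho/F$ be the shortest-path pseudometric obtained by giving the pairs of $F$ length zero.

\subsection{Connectors}
\begin{lemma}\label{lem:connector}
Let $\varrho(F)\le M$, and let $K,N\ge1$ be integers. In polynomial time one can find a set $B$ of at most $N$ pairs, with $\varrho(B)\le2(K+1)M$, that has the following property. For all $x,y\in V$ one can find points $p,q$ in the same component of $(V,B)$ such that
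\[
\varrho(x,p)+\varrho(q,y)\le\Bigl(1+\frac1K\Bigr)(\varrho/F)(x,y)+\frac{4(K+1)M}{N}.
\]
\end{lemma}
\begin{proof}
For each $x,y$, fix a simple path $\pi_{xy}$ with $\varrho(\pi_{xy}\setminus F)=(\varrho/F)(x,y)$. Call a nontrivial subpath $\pi$ of any of these paths \emph{rich} if $\varrho(\pi\setminus F)\le K\varrho(\pi\cap F)$.

We partition $V$ into trees, one tree at a time. Start a tree at any unused point. While some rich path has one endpoint in this tree and all its other points unused, attach that path. Then start the next tree. The attached paths are edge-disjoint, so the trees have total length at most $(K+1)M$.

Let $H$ be the earliest tree that $\pi_{xy}$ meets, and let $x'$ and $y'$ be the first and last points of $\pi_{xy}$ in $H$. When $H$ was completed, all points before $x'$ and after $y'$ were unused. Hence neither the part from $x$ to $x'$ nor the part from $y'$ to $y$ is rich. These parts are edge-disjoint, so
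\[
\varrho(x,x')+\varrho(y',y)\le(1+1/K)(\varrho/F)(x,y).
\]

Put $\lambda=2(K+1)M/N$. Walk along an Euler tour of each tree. Mark the starting point, and mark the current point whenever the distance walked since the last mark exceeds $\lambda$. Let $B$ join consecutive marks of each tour. The tours have total length at most $N\lambda$, which gives both bounds on $B$. Every point of a tree is within $\lambda$ of a mark of that tree. Take $p$ and $q$ to be such marks for $x'$ and $y'$.
\end{proof}

\subsection{Algorithm}
Run the algorithm of Section~\ref{sec:shared} on the complete graph with weights $d$, using $\eps=1$ and a value $R\ge L$ to be fixed later. Then $|P_j|\le52N_{j-1}$ and $d(F)\le3\OPT$. Define
\[
d_j=d/F_{\le j},\qquad W_j=d(F_j\setminus F_{<j}),\qquad h=\lfloor\log L\rfloor+1,
\]
with $d_0=d$. The routes of level $j$ are edge-disjoint paths in $F_j$, so
\begin{equation}\label{eq:W}
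d_{j-1}(P_j)\le W_j,\qquad\sum_jW_j=d(F).
\end{equation}

Let $j^-$ be $j$ with its lowest nonzero binary digit cleared, and put $M_j=\sum_{j^-<i\le j}W_i$. The intervals $(j^-,j]$ containing a given level have distinct lengths, all powers of two. Therefore
\begin{equation}\label{eq:M}
\sum_jM_j\le h\,d(F).
\end{equation}

\paragraph{Frozen structures.}
When level $j$ is built, apply Lemma~\ref{lem:connector} to the pseudometric $d_{j^-}$ and the set $F_{\le j}\setminus F_{\le j^-}$, with $M=M_j$, $K=h$ and $N=N_{j-1}$. The contracted pseudometric is $d_j$. Call the resulting connector $B_j$.

\paragraph{Explicit edges.}
The procedure $\textsc{Connect}(x,y,i)$ outputs the pair $xy$ if $i=0$, or nothing if also $x=y$. If $i>0$, it obtains $p,q$ from the connector $B_i$ and calls
\[
\textsc{Connect}(x,p,i^-)\quad\text{and}\quad\textsc{Connect}(q,y,i^-).
\]
Level $j$ calls $\textsc{Connect}(x,y,j-1)$ for each $xy\in P_j$, and $\textsc{Connect}(x,y,j^-)$ for each $xy\in B_j$. Let $E_j$ be the set of all pairs output. It depends only on levels $1,\dots,j$ and is rebuilt with level $j$. The solution is $Y=E_{\le L}$.

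\subsection{Approximation Analysis}
\begin{lemma}\label{lem:metriccost}
The set $Y$ spans $D$, and $d(Y)=O(h^2)\cdot\OPT$.
\end{lemma}
\begin{proof}
The output of $\textsc{Connect}(x,y,i)$ together with $B_{\le i}$ connects $x$ to $y$. By induction on $j$, the set $E_{\le j}$ spans both $P_j$ and $B_j$. Feasibility now follows from Lemma~\ref{lem:size}.

Measure the pair of a call with index $i$ in $d_i$. A call with $i>0$ replaces a pair of length $\ell$ by two pairs of total length at most
\[
(1+1/h)\,\ell+4(h+1)M_i/N_{i-1}.
\]
Each step of the recursion clears a binary digit, so its depth is at most $h$. Hence every initial length and every additive error is multiplied by at most $(1+1/h)^h\le3$.

Level $j$ starts at most $53N_{j-1}$ recursions, each with at most $2^h\le2L$ calls of any one index. Calls with index $i$ come only from levels $j>i$, so their number is at most
\[
106L\sum_{j>i}N_{j-1}\le212LN_i.
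\]
Since $N_{i-1}=RN_i\ge LN_i$, their additive errors sum to at most $848(h+1)M_i$. Also $d_{j^-}(B_j)\le2(h+1)M_j$. By~\eqref{eq:W} and~\eqref{eq:M},
\[
d(Y)\le3\Bigl(\sum_jW_j+850(h+1)\sum_jM_j\Bigr)=O(h^2)\,d(F).\qedhere
\]
\end{proof}

\subsection{Recourse Analysis}
\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
All sets $E_j$ are initially empty. Each recursion outputs at most $2L$ pairs, so $|E_j|\le106LN_{j-1}$. Level $j$ is rebuilt $\lfloor t/N_j\rfloor$ times in the first $t$ updates. The amortized recourse is therefore at most $212L^2R$.

Choose $R=\lfloor r^{1/3}\rfloor\ge\log n-1$. Then $L=O(\log_rn)=o(\log n)$, so $15L\le R$ for large $n$. This gives $212L^2R\le R^3\le r$. Lemma~\ref{lem:metriccost} gives the ratio, and every step takes polynomial time.
\end{proof}

\begin{remark}[Points revealed online]\label{rem:online}
In~\cite{GK14,LMST26}, a point becomes known only when it first appears in an update. Our algorithm also works in that setting, given an upper bound $n$ on the number of points.

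When a point $z$ appears, replay the stored moat growth with $z$ present. Let $\rho(v)$ be the total dual of the sets containing $v$, so an edge $uv$ between two components has load $\rho(u)+\rho(v)$. The point $z$ remains an inactive singleton until some edge $zv$ is tight, and we then attach it to $v$. From then on $\rho(z)=\rho(v)-d(z,v)$. For $u$ in another component,
\[
\rho(z)+\rho(u)\le d(v,u)-d(z,v)\le d(z,u).
\]
So the old run remains valid in the larger metric, with the same $F_j$ and $P_j$.

The guarantee of Lemma~\ref{lem:connector} also extends to new points. If a shortest path for $\varrho/F$ uses no pair of $F$, take $p=q=x$. Otherwise, apply the guarantee to its first and last points incident to $F$, and use the triangle inequality.
\end{remark}

\section{Lower Bound}\label{sec:lower}
We first analyze a game on the unit interval. We then show that an algorithm with low recourse yields a good player for this game.

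\subsection{The Covering Game}
Fix integers $R$ and $L$ with $16\mid R$, and let $\ell_j=R^{j-L}$. A \emph{$j$-cell} is an interval $[i\ell_j,(i+1)\ell_j)\subseteq[0,1)$ with $i$ an integer. We write $|\cdot|$ for the measure of a subset of the line.

Initially $Z_0=\emptyset$. In round $j=1,\dots,L$, the adversary names a union $X_j$ of $j$-cells. The player then names a union $Z_j\supseteq X_j$ of $j$-cells and pays $|Z_j\setminus Z_{j-1}|$. The adversary wants the total payment to be large compared with $|\bigcup_jX_j|$.

Set $m=144$, $L_0=1$ and $A_0=1/4$, and define
\[
L_{k+1}=m(L_k+1),\qquad A_{k+1}=A_k+\frac{\sqrt{A_k}}{48},\qquad\theta_k=\frac{2A_k}{m}.
\]
Then $L_k\le288^k$ and $A_{k+1}\le2A_k$. The latter gives $\sqrt{A_{k+1}}-\sqrt{A_k}\ge1/116$, so $A_k\ge(k/116)^2$.

\begin{lemma}\label{lem:game}
Suppose that $b$ rounds have been played. Let $I$ be a $(b+L_k)$-cell that is at most half covered by $Z_b$, and normalize measure so that $|I|=1$. For every step function $\omega\ge0$ on $I$, the adversary has a strategy inside $I$ for the next $L_k$ rounds with the following guarantee. If $X$ is the union of its moves, and $C$ is the player's payment inside $I$ during these rounds, then
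\begin{equation}\label{eq:claim}
C\ \ge\ \frac1{16}+\int_X(A_k+\omega)+\frac{\theta_k}{4}|X|^2-\frac{2}{\theta_k}\int_I\omega^2.
\end{equation}
\end{lemma}
\begin{proof}
For $k=0$, the adversary names $I$, and $C\ge1/2$. Since $\omega-2\omega^2/\theta_0\le\theta_0/8$, the right side is at most $1/16+1/4+3\theta_0/8<1/2$.

Assume the lemma for $k$. Write $\Delta=A_{k+1}-A_k$ and $\theta=\theta_{k+1}$, so $\theta_k\le\theta\le2\theta_k$. All sets and integrals below are restricted to $I$.

\paragraph{The strategy.}
Let $b_t=b+t(L_k+1)$. For $t=1,\dots,m$, \emph{layer $t$} consists of rounds $b_{t-1}+1,\dots,b_t$. Its \emph{blocks} are the $b_t$-cells, and the \emph{children} of a block are its $R$ cells of the preceding level. Let $\Pi_t$ replace a function by its average on each block of layer $t$. The last layer has the single block $I$.

Let $U_t$ be the union of the adversary's moves in layer $t$, and let $\nu_t=\sum_{i\le t}\mathbf 1_{U_i}$. Define $u_0=\omega+\Delta$ and, for $t\ge1$,
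\[
u_t=\Pi_t(u_0-\theta\nu_t),\qquad\bar u_t=\Pi_tu_{t-1},\qquad x_t=\Pi_t\mathbf 1_{U_t},\qquad g_t=\max\{u_{t-1}-\bar u_t,0\}.
\]
Then $u_t=\bar u_t-\theta x_t$, and $g_t$ is known before layer $t$ begins.

A block of layer $t$ is \emph{open} if $Z_{b_{t-1}}$ covers at most a quarter of it. Let $o_t$ be the measure of the open blocks. In an open block, at least $R/2$ children are at most half covered. Among these, choose the $R/16$ children with the smallest integrals of $g_t^2$. Together they carry at most one eighth of the block's integral of $g_t^2$. In each chosen child, run the strategy for $k$ with weight $g_t$. Name nothing elsewhere, and nothing in round $b_t$.

Let $C_t$ be the payment inside the chosen children during their games. We sum~\eqref{eq:claim} over these children, weighted by their measures. They fill one sixteenth of each open block, so by Cauchy--Schwarz their squared densities contribute at least $16\int x_t^2$. Hence
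\begin{align}
C_t&\ge\frac{o_t}{256}+\int_{U_t}(A_k+g_t)+4\theta_k\int x_t^2-\frac1{4\theta_k}\int g_t^2\notag\\
&\ge\frac{o_t}{256}+\int_{U_t}(A_k+g_t)+\frac\theta2\int x_t^2-\frac1{2\theta}\int g_t^2.\label{eq:child}
\end{align}

\paragraph{The player cannot close the blocks for free.}
We show that
\begin{equation}\label{eq:overhead}
\Bigl(C-\sum_tC_t\Bigr)+\frac1{256}\sum_to_t\ \ge\ \frac18.
\end{equation}
Let $e_t=|Z_{b_t}\setminus Z_{b_{t-1}}|$. Every block of layer $t$ is contained in $Z_{b_t}$ or disjoint from it. If an open block is contained in $Z_{b_t}$, then at least three quarters of it are newly covered, while its chosen children fill only one sixteenth. Other blocks have no chosen children. So the player pays at least $e_t/2$ outside the chosen children during layer $t$. This proves~\eqref{eq:overhead} if $\sum_te_t\ge1/4$.

Otherwise, since $|Z_b|\le1/2$, we have
\[
|Z_{b_t}|\le\frac34\ \text{ for all }t,\qquad\sum_t|Z_{b_{t-1}}\setminus Z_{b_t}|\le\frac34.
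\]
A block that is neither open nor contained in $Z_{b_t}$ has more than a quarter of its measure in $Z_{b_{t-1}}\setminus Z_{b_t}$. Thus $o_t\ge1/4-4|Z_{b_{t-1}}\setminus Z_{b_t}|$. Summing gives $\sum_to_t\ge m/4-3=33$, which again proves~\eqref{eq:overhead}.

\paragraph{A quadratic potential.}
The function $u_{t-1}-\bar u_t$ has mean zero on each block, and $u_t=\bar u_t-\theta x_t$. Therefore
\[
\int u_{t-1}^2-\int u_t^2=\int(u_{t-1}-\bar u_t)^2+2\theta\int\bar u_tx_t-\theta^2\int x_t^2.
\]
We also have $\int_{U_t}u_{t-1}\le\int_{U_t}g_t+\int\bar u_tx_t$ and $g_t^2\le(u_{t-1}-\bar u_t)^2$. Combining these facts with~\eqref{eq:child} gives
\[
C_t\ge\frac{o_t}{256}+\int_{U_t}(A_k+u_{t-1})+\frac1{2\theta}\Bigl(\int u_t^2-\int u_{t-1}^2\Bigr).
\]
The function $u_m$ is constant. Summing over $t$ and using~\eqref{eq:overhead}, we obtain
\begin{equation}\label{eq:sum}
C\ge\frac18+\sum_t\int_{U_t}(A_k+u_{t-1})+\frac1{2\theta}\Bigl(u_m^2-\int u_0^2\Bigr).
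\end{equation}

\paragraph{Closing the induction.}
The set $U_t$ is a union of $b_{t-1}$-cells, so $\int_{U_t}u_{t-1}=\int_{U_t}(u_0-\theta\nu_{t-1})$. Write $\nu=\nu_m$. Since $\theta=2A_{k+1}/m$,
\[
\sum_t\int_{U_t}(A_k+u_{t-1})=\int\Bigl(\omega\nu+A_{k+1}\Bigl(\nu-\frac{\nu(\nu-1)}m\Bigr)\Bigr)\ge\int_X(A_{k+1}+\omega).
\]
The last step uses $\nu-\nu(\nu-1)/m-1=(\nu-1)(1-\nu/m)\ge0$ for $1\le\nu\le m$.

Next, $\theta|X|\le\theta\int\nu=\int u_0-u_m$. Squaring gives $u_m^2\ge\theta^2|X|^2/2-\int u_0^2$. So the last term of~\eqref{eq:sum} is at least
\[
\frac\theta4|X|^2-\frac1\theta\int u_0^2\ \ge\ \frac\theta4|X|^2-\frac2\theta\int\omega^2-\frac{2\Delta^2}\theta.
\]
Finally, $2\Delta^2/\theta\le2\Delta^2/\theta_k=1/16$. Substituting into~\eqref{eq:sum} yields~\eqref{eq:claim} for $k+1$.
\end{proof}

Take $L=L_k$, $b=0$ and $\omega=0$. Against every player, the adversary ensures
\begin{equation}\label{eq:gamevalue}
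\sum_{j=1}^L|Z_j\setminus Z_{j-1}|\ \ge\ \frac1{16}+A_k|X|,\qquad\text{where }X=\bigcup_jX_j.
\end{equation}

\subsection{From Forests to Moves}
Let $R=s^2$ for an integer $s$, and let $Y$ be a finite set of edges between points of the line. An edge is \emph{$j$-short} if its length is at most $s\ell_j$. A $j$-cell $[u,v)$ is \emph{crossed} if a path of $j$-short edges of $Y$ joins a point at most $u$ to a point at least $v$. Let $\Gamma_j(Y)$ be the union of the crossed $j$-cells, and put $\Gamma_0(Y)=\emptyset$.

\begin{lemma}\label{lem:cross}
For $1\le j\le L$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item If $Y$ and $Y'$ differ in $q$ edges, then $|\Gamma_j(Y)\triangle\Gamma_j(Y')|\le3s\ell_jq$.
\item If $Y$ connects the endpoints of every $j$-cell in $X_j$, then $|X_j\setminus\Gamma_j(Y)|\le2d(Y)/s$.
\item $\sum_{i=1}^L|\Gamma_i(Y)\setminus\Gamma_{i-1}(Y)|\le3d(Y)$.
\end{enumerate}
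\end{lemma}
\begin{proof}
Consider a path from a point at most $u$ to a point at least $v$. It has a subpath with the same property whose interior points all lie in $(u,v)$. Every edge of this subpath overlaps the cell. Note also that an edge of length $\ell$ overlaps $j$-cells of total measure at most $\ell+2\ell_j$.

(a) Whether a cell is crossed depends only on the $j$-short edges that overlap it. Each changed edge therefore affects measure at most $(s+2)\ell_j\le3s\ell_j$.

(b) Let $[u,v)$ be an uncrossed cell of $X_j$. The component of $u$ in the $j$-short edges does not contain $v$, so it is incident to a longer edge of $Y$. Distinct uncrossed cells give distinct components, since otherwise the left cell would be crossed. There are at most $d(Y)/(s\ell_j)$ longer edges, and each is incident to at most two components. Each cell has measure $\ell_j$.

(c) The set $\Gamma_1(Y)$ is covered by the $1$-short edges, so its measure is at most their total length. For $i\ge2$, an $(i-1)$-cell in $\Gamma_i(Y)\setminus\Gamma_{i-1}(Y)$ is traversed by a path of $i$-short edges. Some edge of this path overlaps the cell and is not $(i-1)$-short. Such an edge $e$ has length greater than $\ell_{i-1}$, so it overlaps $(i-1)$-cells of total measure at most $3d(e)$. Each edge is charged for at most one index $i$.
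\end{proof}

\subsection{The Update Sequence}
\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Round $r$ up to an integer. For a value $k$ chosen below, put
\[
L=L_k,\qquad s=400rL^2,\qquad R=s^2.
\]
The metric consists of the $R^L+1$ endpoints of the $0$-cells. Further points may be added anywhere on the line without affecting the proof.

The adversary runs $\textsc{Play}(1)$, where $\textsc{Play}(j)$ repeats the following iteration $R$ times.
\begin{enumerate}[label=(\arabic*)]
\item Record the current solution as $Y_{j-1}$. If $j>1$, set $Z_{j-1}=\Gamma_{j-1}(Y_{j-1})\cup X_{j-1}$.
\item Let $X_j$ be the move of the strategy in~\eqref{eq:gamevalue}, given $Z_0,\dots,Z_{j-1}$. Insert a demand between the endpoints of each $j$-cell in $X_j$.
\item If $j<L$, call $\textsc{Play}(j+1)$. Otherwise record the solution as $Y_L$, and set $Z_L=\Gamma_L(Y_L)\cup X_L$.
\item Delete the demands inserted in step~(2).
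\end{enumerate}
There are $R^j$ iterations at depth $j$. Each makes at most $2R^{L-j}$ updates outside its recursive call. So there are at most $2LR^L$ updates, and the algorithm makes at most $2rLR^L$ changes.

Choose an iteration at depth $L$ uniformly at random. Together with the iterations enclosing it, it determines solutions $Y_1,\dots,Y_L$ and a legal play of the game, which satisfies~\eqref{eq:gamevalue}. When $Y_L$ is recorded, the demands are exactly the cells named in this play. Hence $\OPT\le|X|$ at that time.

For $j<L$, the solutions $Y_j$ and $Y_L$ occur within one uniformly random iteration at depth $j+1$. These iterations are disjoint in time. Thus $Y_j$ and $Y_L$ differ in at most $2rLR^{L-j-1}$ edges in expectation. Parts (a) and (b) of Lemma~\ref{lem:cross} give, for every $1\le j\le L$,
\[
\E\,|Z_j\triangle\Gamma_j(Y_L)|\le3s\ell_j\cdot2rLR^{L-j-1}+\frac{2\,\E\,d(Y_L)}s=\frac{6rL+2\,\E\,d(Y_L)}s.
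\]
By part (c), the player's expected payment is at most
\[
3\,\E\,d(Y_L)+2\sum_j\E\,|Z_j\triangle\Gamma_j(Y_L)|\le\Bigl(3+\frac{4L}s\Bigr)\E\,d(Y_L)+\frac{12rL^2}s\le4\,\E\,d(Y_L)+\frac1{32}.
\]
Comparing with~\eqref{eq:gamevalue}, we conclude that
\begin{equation}\label{eq:final}
4\,\E\,d(Y_L)\ge A_k\,\E|X|+\frac1{32}.
\end{equation}
An $\alpha$-competitive algorithm has $d(Y_L)\le\alpha|X|$, so $\alpha\ge A_k/4=\Omega(k^2)$.

Choose the largest $k$ with $2(400rL_k^2)^{2L_k}+1\le n$. Because $k+1$ fails this condition and $r\ge2$, we have $\log_rn=O(L_{k+1}^2)=2^{O(k+1)}$. Thus $k=\Omega(\log\log_rn)$ once $\log_rn$ exceeds an absolute constant. Below that constant, the bound holds because every ratio is at least one.
\end{proof}

The proof also applies to a randomized algorithm whose current solution is visible to the adversary. One includes its random bits in the expectations and compares expected cost with expected optimum.

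\subsection{Edge Updates with Fixed Demands}
\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:graph}(ii)]
Use the preceding construction with $2r$ in place of $r$. Join consecutive points of the line by edges of weight $R^L$. For each $j$-cell $[u,v)$ with $j\ge1$, add a vertex $z$, the fixed demand $\{u,z\}$, and an edge $zu$ of weight one. There are at most $2R^L+1$ vertices, and the path can be extended to reach $n$.

To simulate inserting the demand $\{u,v\}$, insert a unit edge $zv$ and then delete $zu$. To simulate its deletion, reverse these steps. The graph stays connected, and each simulated update uses two edge updates.

Between simulated updates, every added vertex has exactly one neighbor. Project it to that neighbor, and let $Y$ consist of the projected endpoint pairs of the routes. Then $Y$ spans the simulated demands, and its length is at most the unshared cost. A route ending at $z$ must be removed when its edge at $z$ is deleted. So the projection of a surviving route never changes, and $Y$ has amortized recourse at most $2r$ per simulated update.

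Scale the line to length one. Then $\OPT\le|X|+R^{-L}$. For an algorithm with ratio $\alpha$, inequality~\eqref{eq:final} gives
\[
4\alpha\bigl(\E|X|+R^{-L}\bigr)\ge A_k\,\E|X|+\frac1{32}.
\]
Therefore $\alpha\ge\min\{A_k/4,\ R^L/128\}=\Omega(k^2)=\Omega((\log\log_rn)^2)$.
\end{proof}

\end{document}
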